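\documentclass[leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{subsubsection}

\newcommand{\xr}[1]{\xrightarrow{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\et}{\text{\rm\'et}}

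\begin{document}

\title{On the Witt vector cohomology of $F$-pure degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a smooth projective variety over a $p$-adic field degenerate to an $F$-pure scheme. We prove that the Witt vector cohomology of the special fibre is the whole slope $<1$ part of the isocrystal attached to the generic fibre. Nothing is assumed about the singularities of the total space. This is a $p$-adic counterpart of a theorem of Du Bois and Steenbrink. It computes the number of rational points modulo $q$ from the generic fibre, and it gives an invariant cycle theorem for \'etale cohomology with $\Q_p$-coefficients.
\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a complete discrete valuation ring with quotient field $K$ of characteristic zero and perfect residue field $k$ of characteristic $p$. Let $X$ be a projective flat $R$-scheme with smooth generic fibre. If $k$ has $q=p^a$ elements, the trace formula of Berthelot--Bloch--Esnault \cite{BBE} reads
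$$
\#X(k)\equiv \sum_{i\geq 0}(-1)^i\Tr(F^a\mid H^i(X_k,W\OO_{X_k})\otimes\Q) \mod q.
$$
Its analogue for Witt vectors of finite length, and the Frobenius stable part of these groups, are studied by Chatzistamatiou \cite{Cha}. One would like to determine the right hand side from the variety $X_K$. The candidate is the slope $<1$ part $D^i(X)^{<1}$ of the isocrystal
$$
D^i(X)=D_{\rm pst}(H^i_{\et}(X_{\bar K},\Q_p))
$$
over $W(\bar k)[1/p]$.

The known results put a condition on the total space. If $X$ is semistable, then $H^i(X_{\bar k},W\OO)\otimes \Q\cong D^i(X)^{<1}$ by the work of Hyodo--Kato, Lorenzon and Tsuji \cite{HK,Lor,Ts99}. If $X$ is regular, Berthelot--Esnault--R\"ulling \cite{BER} prove that $H^i(X_K,\OO)=0$ implies $H^i(X_k,W\OO)\otimes\Q=0$. They deduce $\#X(k)\equiv 1 \bmod q$ when $X_K$ is geometrically connected and $H^i(X_K,\OO)=0$ for all $i>0$. For arbitrary models this congruence fails \cite{EX}. A specialization map on rigid cohomology, and a conjecture about it for regular models, can be found in \cite{Wu}.

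For a family over a complex disc, a condition on the special fibre alone is enough. If that fibre has Du Bois singularities, then specialization is an isomorphism on the piece ${\rm gr}^0$ of the Hodge filtration \cite{DB,Ste}. In characteristic $p$, such singularities are mirrored by conditions on the Frobenius \cite{Schw}. Recall that a scheme $Z$ of finite type over $k$ is \emph{$F$-pure} if $\OO_Z\to \Fr_*\OO_Z$ splits locally. This includes normal crossing schemes, Stanley--Reisner schemes and all Frobenius split schemes. An $F$-pure scheme need not be normal or Cohen--Macaulay. Our main result is the following.

\begin{introthm}[cf. Theorem \ref{thm-main}]\label{intro-main}
If $X_k$ is $F$-pure, then for all $i$ there is a canonical Galois equivariant isomorphism of isocrystals
$$
H^i(X_{\bar k},W\OO_{X_{\bar k}})\otimes\Q\xr{\cong} D^i(X)^{<1}.
$$
\end{introthm}

Thus an $F$-pure degeneration has no vanishing cycles of slope $<1$. This is not true for regular models, and it does not extend to slope $1$ (Example \ref{example}). For rational points we obtain the next statement.

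\begin{introthm}[cf. Corollary \ref{cor-congruence}]
Suppose that $k$ has $q$ elements and that $X_k$ is $F$-pure. For every lift $\tau\in \Gal(\bar K/K)$ of the geometric Frobenius and every prime $\ell\neq p$,
$$
\#X(k)\equiv\sum_{i\geq 0}(-1)^i\Tr(\tau\mid H^i_{\et}(X_{\bar K},\Q_\ell)) \mod q.
$$
If $X_K$ is geometrically connected and $H^i(X_K,\OO)=0$ for all $i>0$, then $\#X(k)\equiv 1 \bmod q$.
\end{introthm}

The Frobenius stable part of Witt vector cohomology corresponds to $p$-adic \'etale cohomology \cite[\textsection 2]{Cha}. For this part, Theorem \ref{intro-main} gives an invariant cycle theorem.

\begin{introthm}[cf. Corollary \ref{cor-invariant}]
If $X_k$ is $F$-pure, then for all $i$ and every open subgroup $I$ of the inertia group, specialization is an isomorphism
$$
H^i_{\et}(X_{\bar k},\Q_p)\xr{\cong}H^i_{\et}(X_{\bar K},\Q_p)^{I}.
$$
\end{introthm}

The proof in \cite{BER} uses a trace map for complete intersection morphisms, which is not available here. We work instead with the Witt vectors $W_r\OO_X$ of the total space. The main local result is that their local cohomology behaves like that of a rational singularity, up to a power of $p$ which is \emph{independent of $r$} (Theorem \ref{thm-local}). For $r=1$ such a bound follows from Bhatt's theorems on absolute integral closures \cite{Bha}. The point is that the bound does not grow with $r$. To prove this we combine the relation $FV=p$ with Ma's theorem that the local cohomology of an $F$-pure ring is anti-nilpotent \cite{Ma}. A different passage from an $F$-pure fibre to the total space is known for complete intersections \cite[Theorem~6.6]{BMP}.

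In order to globalize, we send both sides of Theorem \ref{intro-main} to a space of sequences in $H^i(X_{\bar K},\OO)$. We use ghost components on the left and iterates of the Frobenius on the right. The link between the two is familiar from the work of Katz and Stienstra on expansion coefficients and formal groups \cite{Katz,Sti}. The local result gives surjectivity in the top degree, and injectivity for the complement of an ample divisor. An induction on the dimension then gives everything.

\section{Local cohomology of Witt vectors}

\subsection{}
Let $R,K,k$ be as in the introduction. Until the end of Section \ref{section-comparison} we suppose that $k$ is \emph{algebraically closed}. We fix a uniformizer $\pi$ and write $pR=\pi^eR$. We set $W=W(k)$ and $K_0=W[1/p]$, with Frobenius $\sigma$. A \emph{base change} means a base change to the ring of integers of a finite extension of $K$ in $\bar K$. It does not change special fibres.

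For a commutative ring $J$, possibly without unit, $W_r(J)$ denotes the Witt vectors of length $r$. We have the ghost components
$$
w_j(a_0,\dots,a_{r-1})=\sum_{i\leq j}p^ia_i^{p^{j-i}},\qquad 0\leq j<r,
$$
and the maps $F:W_{r+1}\to W_r$ and $V:W_r\to W_{r+1}$. They satisfy $FV=p$ and $w_jF=w_{j+1}$, and the kernel of $w_0$ is the image of $V$.

\begin{lemma}\label{lemma-ghost}
Let $J$ be an ideal in a ring without $p$-torsion. Then
$$
(w_j)_{j<r}:W_r(pJ)\xr{}\bigoplus_{j<r}p^{j+1}J
$$
is an isomorphism of groups.
\begin{proof}
If $a_i\in pJ$ then $p^ia_i^{p^{j-i}}\in p^{j+1}J$, because $p^{j-i}\geq j-i+1$. So the map is well defined. For $b_j\in p^{j+1}J$, the equations $w_j(a)=b_j$ can be solved successively and uniquely for $a_0,a_1,\ldots\in pJ$.
\end{proof}
\end{lemma}

\begin{definition}
An \emph{$F$-pure degeneration} is a projective flat $R$-scheme $X$ such that $X_K$ is smooth and $X_k$ is $F$-pure. A \emph{modification} of an integral projective flat $R$-scheme $X$ is a projective birational morphism $X'\to X$ such that $X'$ is integral and $X'_K$ is smooth.
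\end{definition}

The special fibre of an $F$-pure degeneration $X$ is reduced. Hence $X$ is normal, and its connected components are integral with geometrically connected generic fibre. A base change of $X$ is again an $F$-pure degeneration.

\subsection{}\label{subsection-local}
Let $X$ be a connected $F$-pure degeneration of relative dimension $n$, and let $x\in X$ be a closed point. The completion $A$ of $\OO_{X,x}$ is a normal domain of dimension $n+1$. Let $A^+$ be its integral closure in an algebraic closure of its quotient field.

We view $A$-modules, as well as $W_r(A)$ and $W_r(A^+)$, as sheaves on $\Spec A$. In this section $H^i(-)$ means cohomology with support in the closed point. By d\'evissage, $H^i(W_r(A))=H^i_x(X,W_r\OO_X)$. We write $\Fr$ for the maps induced by taking $p$-th powers. We will use the following results.

\begin{itemize}
\item[(A)] If $E\subset H^i(A/\pi)$ is a submodule with $\Fr(E)\subset E$, then $\Fr$ is injective on $H^i(A/\pi)/E$. This holds because $A/\pi$ is $F$-pure \cite[Theorem~1.1]{Ma}.
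\item[(B)] We have $H^i(A^+/p)=0$ for $i<n$ \cite[Theorem~1.1]{Bha}. Consequently $H^i(W_r(A^+))=0$ for $i\leq n$ and all $r$, and $H^i(A^+/\pi)=0$ for $i<n$.
\item[(C)] If $Z\to\Spec A$ is proper and birational with $Z$ integral, and $Z^+$ is the absolute integral closure of $Z$, then $A^+/p\to R\Gamma(Z^+,\OO/p)$ is a quasi-isomorphism \cite[Theorem~1.11]{Bha}.
\end{itemize}

The next lemma is the usual discriminant argument from tight closure theory; see \cite{MS} for its use in mixed characteristic.

\begin{lemma}\label{lemma-bound}
There is an integer $c\geq 1$ such that $p^c$ kills the kernel of $H^i(A)\to H^i(A^+)$ for all $i$.
\begin{proof}
Let $y$ be a maximal ideal of $A[1/p]$. It suffices to find an element of $A$ outside $y$ which kills these kernels.

Embed an affine neighbourhood $U$ of $x$ into an affine space over $R$, with $x$ at the origin of the special fibre. The ideal $y$ defines a closed point of $U_K$. We choose linear forms $t_1,\dots,t_n$ over $R$ with two properties. First, $\pi,t_1,\dots,t_n$ is a system of parameters of $A$. Second, $t:U_K\to\mathbb{A}^n_K$ is \'etale along the whole fibre through $y$. The first property holds for a general choice modulo $\pi$. The second holds for a general choice over $K$, by Bertini's theorem. Both can be achieved, since the lifts of a $k$-point of an affine space are Zariski dense in the generic fibre.

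Now $A$ is finite over $P=R[[t_1,\dots,t_n]]$, and there is $h\in P$ outside $y$ such that $A_h$ is \'etale over $P_h$. Let $A'\subset A^+$ be the normalization of $P$ in a Galois closure of the quotient field of $A$. Let $\Sigma$ be the set of $P$-embeddings $A\to A'$. The map of finite $A'$-modules $A\otimes_PA'\to\prod_{\Sigma}A'$ is bijective after inverting $h$. Therefore, for some $N$, multiplication by $h^N$ on $A\otimes_PA^+$ factors through
$$
A\otimes_PA^+\xr{}\prod_{\Sigma}A^+.
$$

Suppose that $\eta\in H^i(A)$ vanishes in $H^i(A^+)$. Each element of $\Sigma$ extends to a $P$-automorphism of $A^+$, so $\eta$ vanishes in $H^i(\prod_\Sigma A^+)$. Thus $h^N\eta$ vanishes in $H^i(A\otimes_PA^+)$. By the direct summand theorem \cite{And}, $P\to A^+$ is a filtered colimit of split injections of $P$-modules. Hence $h^N\eta=0$.
\end{proof}
\end{lemma}

\subsection{}
We set
$$
Q=A^+/A,\qquad Q_r=W_r(A^+)/W_r(A).
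$$
Since $A$ is normal, $Q$ has no $p$-torsion. We have maps $F:Q_{r+1}\to Q_r$ and exact sequences
$$
0\xr{}Q_r\xr{V}Q_{r+1}\xr{w_0}Q\xr{}0.
$$
So $Q_r$ has no $p$-torsion, and these sequences stay exact modulo any power of $p$.

For $1\leq t\leq e$ put $t'=\min\{pt,e\}$. Taking $p$-th powers gives additive maps $\Fr:Q/\pi^t\to Q/\pi^{t'}$. As maps $Q_{r+1}/p\to Q/p$ we have $w_0F=\Fr\circ w_0$.

\begin{proposition}\label{prop-lifting}
For all $i<n$ and all $m,r\geq 1$ the map
$$
w_0:H^i(Q_r/p^m)\xr{}H^i(Q/p^m)
$$
is surjective.
\begin{proof}
We use induction on $m$, for all $r$ simultaneously. Put $s_0=e(m-1)$ and $E=H^i(Q/\pi)$. By (B), $E$ is a $\Fr$-stable submodule of $H^{i+1}(A/\pi)$. Let $E_s\subset E$ be the image of $H^i(Q/\pi^s)$, and let $E'\subset E$ be the image of $H^i(Q_r/p^m)$. Multiplication by Teichm\"uller elements shows that $E'$ is an $A$-submodule. We have
$$
E'\subset E_{s_0+e}\subset\dots\subset E_{s_0+1}.
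$$

In a first step we show that
\begin{equation}\label{eq-claim}
\Fr(E_{s_0+t})\subset E_{s_0+t'}\quad\text{for $1\leq t\leq e$},\qquad \Fr(E_{s_0+e})\subset E'.
\end{equation}

Suppose $m=1$. The first inclusion is clear. Since $FV=p$, the map $F$ induces an additive map $Q=Q_{r+1}/VQ_r\to Q_r/p$. It factors through $Q/p$, and its composition with $w_0$ is $\Fr$. This gives the second inclusion.

Suppose $m>1$. We denote by $\delta$ the boundary maps of the sequences
$$
0\xr{}Q_\bullet/p\xr{p^{m-1}}Q_\bullet/p^m\xr{}Q_\bullet/p^{m-1}\xr{}0.
$$
They commute with $F$ and $w_0$. A class $u\in H^i(Q/p^{m-1})$ lifts to $H^i(Q/\pi^{s_0+t})$ if and only if $\delta u$ vanishes in $H^{i+1}(Q/\pi^t)$.

Let $z\in E_{s_0+t}$. It is the image of a class $u\in H^i(Q/p^{m-1})$ which has such a lift. By induction, $u=w_0(\xi)$ for some $\xi\in H^i(Q_{r+1}/p^{m-1})$. The image of $w_0(F\xi)$ in $E$ is $\Fr(z)$. Moreover,
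$$
\delta(w_0F\xi)=w_0F(\delta\xi)=\Fr(\delta u)
$$
vanishes in $H^{i+1}(Q/\pi^{t'})$. Thus $\Fr(z)\in E_{s_0+t'}$.

If $t=e$, then $w_0(\delta\xi)=\delta u=0$. So $\delta\xi=V\zeta$ with $\zeta\in H^{i+1}(Q_r/p)$, and
$$
\delta(F\xi)=FV\zeta=p\zeta=0.
$$
Therefore $F\xi$ lifts to $H^i(Q_r/p^m)$, and $\Fr(z)\in E'$. This proves \eqref{eq-claim}.

By \eqref{eq-claim}, $E'$ is stable under $\Fr$, and a power of $\Fr$ maps $E_{s_0+1}$ into $E'$. Now (A) implies
\begin{equation}\label{eq-equal}
E_s=E'\quad\text{for $s_0<s\leq em$.}
\end{equation}

In a second step we deduce the assertion. Let $L\subset H^i(Q/p^m)$ be the image of $w_0$. It is an $A$-submodule. Let $L_s$ be the image of
$$
\pi^{em-s}:H^i(Q/\pi^s)\xr{}H^i(Q/p^m).
$$
We have $L_{s_0}\subset L$. For $m=1$ this is trivial. For $m>1$ it follows from the induction hypothesis and the map $p:Q_r/p^{m-1}\to Q_r/p^m$.

Suppose that $L_{s-1}\subset L$ for some $s$ with $s_0<s\leq em$, and let $z\in H^i(Q/\pi^s)$. By \eqref{eq-equal} there is $u\in L$ with the same image in $E$ as $z$. The difference between $z$ and the reduction of $u$ comes from $H^i(Q/\pi^{s-1})$ under multiplication by $\pi$. So the image of $z$ in $L_s$ lies in $\pi^{em-s}u+L_{s-1}\subset L$. We conclude that $L$ contains $L_{em}=H^i(Q/p^m)$.
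\end{proof}
\end{proposition}

\begin{thm}\label{thm-local}
Let $X$ be a connected $F$-pure degeneration of relative dimension $n$, and let $x\in X$ be a closed point. There is an integer $c$ such that the following holds for all $r\geq 1$.
\begin{itemize}
\item[(i)] For $i\leq n$, the group $H^i_x(X,W_r\OO_X)$ is killed by $p^c$, and $w_0$ maps it onto $H^i_x(X,\OO_X)$.
\item[(ii)] For every modification $g:X'\to X$, the kernel of
$$
H^{n+1}_x(X,W_r\OO_X)\xr{}H^{n+1}_x(X,Rg_*W_r\OO_{X'})
$$
is killed by $p^c$.
\end{itemize}
\begin{proof}
Let $i\leq n$. By (B),
\begin{equation}\label{eq-kernel}
H^i(Q_r)=\ker\bigl(H^{i+1}(W_r(A))\to H^{i+1}(W_r(A^+))\bigr).
\end{equation}
Choose $c$ as in Lemma \ref{lemma-bound}. Then $p^c$ kills $H^i(Q)$, so every class in $H^i(Q)$ is the boundary of a class in $H^{i-1}(Q/p^c)$. By Proposition \ref{prop-lifting}, it has a lift to $H^i(Q_r)$ which is killed by $p^c$. The kernel of $w_0$ on $H^i(Q_r)$ is $VH^i(Q_{r-1})$. By induction on $r$, the group $H^i(Q_r)$ is killed by $p^c$.

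For (i): By \eqref{eq-kernel} and (B), we have $H^i(W_r(A))=H^{i-1}(Q_r)$ for $i\leq n$.

For (ii): Let $Z$ be the component of $X'\times_X\Spec A$ which dominates $\Spec A$, with its reduced structure, and let $f:Z^+\to\Spec A$ be the natural map. By (C), $p$ acts invertibly on the cone of $A^+\to Rf_*\OO$, so this cone has no local cohomology. By d\'evissage,
$$
H^{n+1}(W_r(A^+))\cong H^{n+1}(Rf_*W_r\OO).
$$
Since $Z^+$ maps to $X'$, the kernel in (ii) is contained in $H^n(Q_r)$.
\end{proof}
\end{thm}

\section{Ghost components and $p$-adic Hodge theory}

\subsection{}
Let $X$ be a projective flat $R$-scheme. Let $\II$ be either $\OO_X$ or the ideal of an effective Cartier divisor $H$ which is flat over $R$. We define
$$
M^i(X,\II)=\varprojlim_rH^i(X,W_r(\II/p\II)),\qquad M^i(X)=M^i(X,\OO_X).
$$
The terms of the limit are $W$-modules of finite length. So there is a long exact sequence
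\begin{equation}\label{eq-les}
\dots\xr{}M^i(X,\II)\xr{}M^i(X)\xr{}M^i(H)\xr{\partial}M^{i+1}(X,\II)\xr{}\dots
\end{equation}
The scheme $X\otimes\Z/p$ is a nilpotent thickening of $X_k$. By \cite[Proposition~2.1]{BBE},
$$
M^i(X)_\Q=H^i(X_k,W\OO_{X_k})\otimes\Q.
$$

For a finite dimensional $K$-vector space $E$ we set
$$
\mc{S}(E)=\frac{\{(a_j)_{j\geq 0}\in E^{\mathbb{N}};\ (a_j)_j\text{ is bounded}\}}{\{(a_j)_{j\geq 0}\in E^{\mathbb{N}};\ (p^{-j}a_j)_j\text{ is bounded}\}}.
$$
Choosing a basis shows that $\mc{S}(E)=\mc{S}(K)\otimes_KE$. We use this formula to define $\mc{S}(E)$ for $\bar K$-vector spaces too. The functor $\mc{S}$ is exact, and on $\bar K$-vector spaces it is not changed by a finite extension of $K$.

By Lemma \ref{lemma-ghost}, the ghost component $w_j$ induces maps $W_{j+1}(\II/p\II)\to\II/p^{j+1}\II$ and
$$
w_j:M^i(X,\II)\xr{}H^i(X,\II/p^{j+1}\II).
$$
Choose $b$ such that $p^b$ kills the torsion of $H^{i+1}(X,\II)$. For $\alpha\in M^i(X,\II)$, the class $p^bw_j(\alpha)$ lifts to a class $a_j\in H^i(X,\II)$, which is unique modulo $p^{j+1}$.

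\begin{definition}
We define
$$
\gamma:M^i(X,\II)_\Q\xr{}\mc{S}(H^i(X_{\bar K},\II)),\qquad \gamma(\alpha)=(p^{-b}a_j)_j.
$$
\end{definition}

The map $\gamma$ is additive and does not depend on the choices. It commutes with pullback, with base change, and with the maps in \eqref{eq-les}. It turns $F$ into the shift $(a_j)\mapsto(a_{j+1})$, and multiplication by $\lambda\in K_0$ into $(a_j)\mapsto(\sigma^j(\lambda)a_j)$. For $\alpha\in M^i(X,\II)$ we have $\gamma(\alpha)=0$ if and only if a single power of $p$ kills all the classes $w_j(\alpha)$.

\subsection{}
Suppose that $X_K$ is smooth. We set
$$
D^i(X)=\bigcup_{K'}\bigl(B_{\rm st}\otimes H^i_{\et}(X_{\bar K},\Q_p)\bigr)^{\Gal(\bar K/K')},
$$
where $K'$ runs over the finite extensions of $K$. This is a $(\varphi,N)$-module over $K_0$ with non-negative slopes. There is a functorial isomorphism
$$
D^i(X)\otimes_{K_0}\bar K\cong H^i_{\rm dR}(X_{\bar K}),
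$$
and the Hodge filtration makes $D^i(X)$ weakly admissible \cite{Fon,Ts99,Ts02}. That is, $t_H(D')\leq t_N(D')$ for every $(\varphi,N)$-submodule $D'$. Here $t_H$ is the sum of the jumps of the filtration and $t_N$ is the sum of the slopes, both counted with multiplicities.

Since $N$ lowers slopes by one, it vanishes on $D^i(X)^{<1}$. In particular, on this part nothing depends on the choice of a $p$-adic logarithm. Let
$$
\pr:D^i(X)\xr{}H^i(X_{\bar K},\OO)
$$
be the projection to ${\rm gr}^0$. As the slopes are non-negative, we can define
$$
\gamma:D^i(X)^{<1}\xr{}\mc{S}(H^i(X_{\bar K},\OO)),\qquad\gamma(v)=(\pr(\varphi^jv))_j.
$$
This map is also compatible with pullback. It treats $\varphi$ and the scalars in the same way as the first map $\gamma$.

\begin{lemma}\label{lemma-injective}
The map $\gamma$ is injective on $D^i(X)^{<1}$.
\begin{proof}
Its kernel $D'$ is a sub-isocrystal. After a base change, $\pr$ takes values in $H^i(X_K,\OO)$. Choose a $W$-lattice $L\subset D'$ and an $R$-lattice $\Lambda\subset H^i(X_K,\OO)$. There are $b\geq 0$ and $\lambda<1$ such that for all $j$,
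$$
\pr(\varphi^jL)\subset p^{j-b}\Lambda,\qquad p^{\lceil\lambda j\rceil+b}L\subset\varphi^jL.
$$
The first inclusion holds because $\gamma$ vanishes on a basis of $L$. The second holds because the slopes of $D'$ are $<1$. Letting $j\to\infty$ gives $\pr(L)=0$. So $D'\otimes\bar K$ lies in the first step of the Hodge filtration. If $D'\neq 0$, then $t_H(D')\geq\dim D'>t_N(D')$, which contradicts weak admissibility.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop-semistable}
Let $Y$ be projective and strictly semistable over $R$. There is an isomorphism $D^i(Y)^{<1}\to M^i(Y)_\Q$ which commutes with $\gamma$.
\begin{proof}
Let $S$ be the $p$-adically completed divided power envelope of $W[u]\to R$, $u\mapsto\pi$. It has the log structure defined by $u$ and the Frobenius $\varphi$ with $\varphi(u)=u^p$. Give $Y$ the log structure of its special fibre. Put $Y_m=Y\otimes\Z/p^m$ and
$$
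\mc{D}=\varprojlim_mH^i_{\rm crys}(Y_1/(S/p^m)).
$$
The map $u\mapsto 0$ sends $\mc{D}_\Q$ onto the log crystalline cohomology of $Y_k$, which is $D^i(Y)$ by Tsuji's theorem. This map has a unique $K_0$-linear section $s$ commuting with $\varphi$. The composition of $s$ with $u\mapsto\pi$ is the comparison map $D^i(Y)\to H^i_{\rm dR}(Y_K)$; see \cite[\textsection 5]{HK} and \cite[\textsection 4.4]{Ts99}.

Evaluation on the thickenings $Y_1\subset Y_m$ gives a map $\epsilon:\mc{D}\to H^i(Y,\OO_Y)$. By the above, $\pr=\epsilon\circ s$.

We equip the scheme $W_r(Y_1)$ with the Teichm\"uller lift of the log structure and with the canonical divided powers on the image of $V$. Via $u\mapsto[\pi]$ it is an object of the log crystalline site of $Y_1$ over $S/p^r$. Evaluation on these objects gives a $W$-linear map $\rho:\mc{D}\to M^i(Y)$.

The ring homomorphism $w_j:W_{j+1}(\OO_Y/p)\to\OO_Y/p^{j+1}$ respects divided powers, since it comes from a homomorphism of rings without $p$-torsion. It sends $[a]$ to $a^{p^j}$ and acts on $W$ by $\sigma^j$. Thus it defines a morphism of logarithmic divided power thickenings $Y_{j+1}\to W_{j+1}(Y_1)$. This morphism lies over $\varphi^j:S\to S$ and extends the $j$-th power of the Frobenius of $Y_1$. By the definition of the Frobenius on crystalline cohomology,
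$$
w_j\circ\rho\equiv\epsilon\circ\varphi^j \mod p^{j+1}.
$$

Therefore $\gamma(\rho s(v))=\gamma(v)$ for $v\in D^i(Y)^{<1}$. By Lemma \ref{lemma-injective}, the map $\rho s$ is injective on $D^i(Y)^{<1}$. The spaces $D^i(Y)^{<1}$ and $M^i(Y)_\Q$ have the same dimension, because the slope spectral sequence degenerates up to torsion (\cite[3.1]{Lor}; see also the proof of \cite[Theorem~2.1]{BER}). So $\rho s$ is bijective.
\end{proof}
\end{proposition}

\subsection{}
Alterations give a weaker statement for an arbitrary model.

\begin{proposition}\label{prop-general}
Let $X$ be projective and flat over $R$, with smooth and geometrically connected generic fibre. After a base change there is a modification $g:X'\to X$ such that the following holds for all $i$.
\begin{itemize}
\item[(i)] $\gamma(M^i(X)_\Q)\subset\gamma(D^i(X)^{<1})$.
\item[(ii)] If $\alpha\in M^i(X)_\Q$ and $\gamma(\alpha)=0$, then $g^*\alpha=0$.
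\item[(iii)] $g^*\gamma(D^i(X)^{<1})\subset\gamma(M^i(X')_\Q)$.
\end{itemize}
\begin{proof}
After a base change there is an alteration $f:Y\to X$ with $Y$ projective and strictly semistable \cite[Theorem~6.5]{dJ}.

For (i): The trace gives a Galois equivariant left inverse of $f^*$ on the \'etale cohomology of the geometric generic fibres. It induces left inverses $\theta$ of $f^*$ on $D^i$ and on ${\rm gr}^0$, and these commute with $\gamma$. For $\alpha\in M^i(X)_\Q$, Proposition \ref{prop-semistable} gives $v\in D^i(Y)^{<1}$ with $\gamma(v)=\gamma(f^*\alpha)$. Then $\gamma(\alpha)=\gamma(\theta v)$.

Let $G$ be the group of a Galois closure of the function field of $Y$ over that of $X$. Choose a normal projective model $Y'$ of this Galois closure which dominates $Y$ and on which $G$ acts. Let $h:Y'\to X'=Y'/G$ be the quotient. Then $X'\to X$ is projective and birational. We claim that
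\begin{equation}\label{eq-invariants}
h^*:M^i(X')_\Q\xr{\cong}M^i(Y')_\Q^G.
\end{equation}

Let $p^b$ be the exact power of $p$ dividing $|G|$. If a local section $a$ of $h_*\OO_{Y'}$ is invariant modulo $p$, then $\prod_{\nu\in G}(T-\nu a)\equiv(T-a)^{|G|}$ modulo $p$. Comparing coefficients shows that $a^{p^b}$ lies in the subring $\OO_{X'}/p$. Since $p=VF$ in characteristic $p$, the cokernel of the injection
$$
W_r(\OO_{X'}/p)\xr{}(h_*W_r(\OO_{Y'}/p))^G
$$
is killed by $p^b$ for all $r$. Taking invariants commutes with cohomology up to groups killed by $|G|$. This proves \eqref{eq-invariants}.

For (ii): Proposition \ref{prop-semistable} and Lemma \ref{lemma-injective} give $f^*\alpha=0$. By \eqref{eq-invariants}, $\alpha$ vanishes on $X'$.

For (iii): Let $v\in D^i(X)^{<1}$. There is $\beta\in M^i(Y)_\Q$ with $\gamma(\beta)=f^*\gamma(v)$. We pull $\beta$ back to $Y'$ and average over $G$. Averaging does not change its image under $\gamma$, which is invariant. By \eqref{eq-invariants}, the average comes from a class $\beta'$ on $X'$. Since $H^i(X'_K,\OO)\to H^i(Y'_K,\OO)$ is injective, $\gamma(\beta')$ is the pullback of $\gamma(v)$.

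Finally, (ii) and (iii) remain true after blowing up $X'$. By Hironaka's theorem we can make $X'_K$ smooth.
\end{proof}
\end{proposition}

\begin{definition}
In view of Proposition \ref{prop-general}(i) and Lemma \ref{lemma-injective}, there is a unique map
$$
\spe:H^i(X_k,W\OO_{X_k})\otimes\Q\xr{}D^i(X)^{<1}
$$
with $\gamma\circ\spe=\gamma$. For a disjoint union of such schemes $X$ we define $\spe$ componentwise.
\end{definition}

By uniqueness, $\spe$ is a morphism of isocrystals which is functorial in $X$ and is not affected by base change. It is injective if and only if $\gamma$ is injective on $M^i(X)_\Q$.

\section{Comparison with the generic fibre}\label{section-comparison}

\subsection{}
Let $X$ be a connected $F$-pure degeneration of relative dimension $n$. Each part of Theorem \ref{thm-local} has a global consequence. Recall that $Rg_*\OO_{X'_K}=\OO_{X_K}$ for every modification $g:X'\to X$.

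\begin{proposition}\label{prop-top}
For every modification $g:X'\to X$ we have
$$
\gamma(M^n(X')_\Q)\subset g^*\gamma(M^n(X)_\Q).
$$
\begin{proof}
Let $C_r$ be the cone of $W_r\OO_X\to Rg_*W_r\OO_{X'}$. It is an iterated extension of $r$ copies of $C_1$. Since $X$ is normal, the cohomology sheaves of $C_1$ are the sheaves $R^bg_*\OO_{X'}$ for $b>0$. They are supported in $X_k$. Over the support of $R^bg_*\OO_{X'}$ the fibres of $g$ have dimension $\geq b$. As $\dim X'_k=n$, this support has dimension $\leq n-b$.

Choose a finite set $T$ of closed points which meets every irreducible component of each of these supports. A scheme of dimension $\leq d$ without proper components has no coherent cohomology in degree $d$, by Lichtenbaum's theorem. So $H^{n-b}(X\setminus T,R^bg_*\OO_{X'})=0$ for $b>0$, and hence $H^n(X\setminus T,C_r)=0$. It follows that
$$
H^n_T(X,C_r)\xr{}H^n(X,C_r)=H^n_{X_k}(X,C_r)
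$$
is surjective. Applying Theorem \ref{thm-local}(ii) to the points of $T$, we find $c$, independent of $r$, such that $p^c$ kills the kernel of
\begin{equation}\label{eq-top}
H^{n+1}_{X_k}(X,W_r\OO_X)\xr{}H^{n+1}_{X'_k}(X',W_r\OO_{X'}).
\end{equation}

Let $\beta\in M^n(X')$. Coherent cohomology on $X'$ vanishes in degree $n+1$. By Lemma \ref{lemma-ghost}, the component of $\beta$ of length $r$ lifts to $\tilde\beta\in H^n(X',W_r\OO_{X'})$. We regard its restriction to the generic fibre as an element of $H^n(X_K,W_r\OO)$. The boundary of this element lies in the kernel of \eqref{eq-top}. Thus there is $\tilde\alpha\in H^n(X,W_r\OO_X)$ such that $g^*\tilde\alpha-p^c\tilde\beta$ vanishes on $X'_K$.

The ghost components of this difference are torsion elements of the finite $R$-module $H^n(X',\OO_{X'})$. After enlarging $c$, still independently of $r$, we see that the set
$$
\{\alpha\in H^n(X,W_r(\OO_X/p));\ w_j(g^*\alpha)=p^cw_j(\beta)\text{ for all $j<r$}\}
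$$
is non-empty for every $r$. These sets are cosets of submodules in $W$-modules of finite length, and they form a projective system. So the limit contains an element $\alpha\in M^n(X)$, and $g^*\gamma(\alpha)=p^c\gamma(\beta)$.
\end{proof}
\end{proposition}

The second consequence is a weak Lefschetz statement. Like the vanishing theorem for affine Cohen--Macaulay schemes in \cite{Cha}, it is proved by duality. Theorem \ref{thm-local}(i) replaces the Cohen--Macaulay hypothesis.

\begin{proposition}\label{prop-lefschetz}
Let $\mc{L}$ be an ample line bundle on $X$. There are an integer $d_0$ and a finite set $T$ of closed points with the following property. Let $d\geq d_0$, and let $H\in|\mc{L}^d|$ be flat over $R$ and disjoint from $T$, with ideal $\II$. Then $\gamma$ is injective on $M^i(X,\II)_\Q$ for all $i$, and
$$
H^i(X_K,\II)=0,\qquad M^i(X,\II)_\Q=0\qquad\text{for all $i\neq n$.}
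$$
\begin{proof}
Let $\omega$ be the normalized dualizing complex of $X$. Choose $T$ such that it contains a specialization of every associated point of every sheaf $\mc{H}^{-i}(\omega)$. For large $d$, Grothendieck duality and Serre vanishing identify the Matlis dual of $H^i_{X_k}(X,\II)$ with
$$
H^0(X,\mc{H}^{-i}(\omega)\otimes\mc{L}^d).
$$
This module injects into the product of the completed stalks at the points of $T$. By local duality, the map
$$
H^i_T(X,\OO_X)=H^i_T(X,\II)\xr{}H^i_{X_k}(X,\II)
$$
is surjective.

Let $i\leq n$. By Theorem \ref{thm-local}(i), $w_0:H^i_T(X,W_r\OO_X)\to H^i_T(X,\OO_X)$ is surjective. So every class in $H^i_{X_k}(X,W_r\II)$ is the sum of a class supported in $T$ and a class in the image of $V$. By induction on $r$, the group $H^i_{X_k}(X,W_r\II)$ is a quotient of $H^i_T(X,W_r\OO_X)$. Using Theorem \ref{thm-local}(i) again, we find $c$, independent of $r$, such that $p^c$ kills the kernel of
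\begin{equation}\label{eq-restriction}
H^i(X,W_r\II)\xr{}H^i(X_K,W_r\II).
\end{equation}

Let $\alpha\in M^i(X,\II)$ satisfy $\gamma(\alpha)=0$. After multiplying by a power of $p$, we may suppose that $w_j(\alpha)=0$ for all $j$. Lemma \ref{lemma-ghost} gives an exact sequence
$$
0\xr{}W_r\II\xr{}W_r(\II/p\II)\oplus\bigoplus_{j<r}\II\xr{}\bigoplus_{j<r}\II/p^{j+1}\II\xr{}0.
$$
It shows that the component of $\alpha$ of length $r$ lifts to a class in $H^i(X,W_r\II)$ whose ghost components all vanish. On $X_K$ the ghost map is an isomorphism, so this class lies in the kernel of \eqref{eq-restriction}. Hence $p^c\alpha=0$.

For $i>n$ all the groups are zero. For $i<n$ and large $d$ we have $H^i(X_K,\II)=0$, and then $M^i(X,\II)_\Q=0$ by the injectivity of $\gamma$.
\end{proof}
\end{proposition}

\subsection{}
We need sufficiently many hypersurface sections. Suppose $n\geq 1$, and let $g:X'\to X$ be a modification. For large $d$ we can find $H\in|\mc{L}^d|$ such that:
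\begin{itemize}
\item[(a)] $H$ is an $F$-pure degeneration, and Proposition \ref{prop-lefschetz} applies to it;
\item[(b)] $H'=g^{-1}(H)$ is flat over $R$, and $H'\to H$ is a modification over each connected component of $H$.
\end{itemize}
Indeed, a general hypersurface section of $X_k$ is $F$-pure, by the Bertini theorem of Schwede--Zhang \cite{SZ}. It also avoids $T$, the generic points of $X_k$, and the images of the associated points of $X'_k$. For large $d$ its equation lifts to $X$, and for each lift $H$ both $H$ and $H'$ are flat. The lifts are Zariski dense in $H^0(X_K,\mc{L}^d)$. By Bertini's theorem in characteristic zero, we can choose one for which $H_K$ and $H'_K$ are smooth and $H'_K\to H_K$ is birational.

\begin{thm}\label{thm-main}
Let $X$ be an $F$-pure degeneration. For all $i$ the map
$$
\spe:H^i(X_k,W\OO_{X_k})\otimes\Q\xr{}D^i(X)^{<1}
$$
is an isomorphism.
\begin{proof}
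We may suppose that $X$ is connected, and we use induction on its relative dimension $n$. For $i>n$ the source is zero, and so is the target by Lemma \ref{lemma-injective}. For $n=0$ we have $X=\Spec R$ and the assertion is clear.

Let $n\geq 1$. After a base change we choose $g:X'\to X$ as in Proposition \ref{prop-general}. Then we choose $H$ with the properties (a) and (b), and we let $\II$ be its ideal.

\emph{Surjectivity for $i=n$.} By Proposition \ref{prop-general}(iii) and Proposition \ref{prop-top},
$$
g^*\gamma(D^n(X)^{<1})\subset\gamma(M^n(X')_\Q)\subset g^*\gamma(M^n(X)_\Q).
$$
The claim follows because $g^*$ is injective on $H^n(X_{\bar K},\OO)$.

\emph{Injectivity for $i=n$.} Let $\alpha\in M^n(X)_\Q$ with $\gamma(\alpha)=0$. Then $g^*\alpha=0$ by Proposition \ref{prop-general}(ii). Since $M^n(H)=0$, the class $\alpha$ lifts to $\alpha_0\in M^n(X,\II)_\Q$. The sequence \eqref{eq-les} for $H'\subset X'$ gives
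$$
g^*\alpha_0=\partial\beta\quad\text{for some $\beta\in M^{n-1}(H')_\Q$.}
$$
Proposition \ref{prop-top}, applied to $H$, gives $\alpha_H\in M^{n-1}(H)_\Q$ with $g^*\gamma(\alpha_H)=\gamma(\beta)$. Then $g^*\gamma(\alpha_0-\partial\alpha_H)=0$. By the projection formula, $g^*$ is injective on $H^n(X_{\bar K},\II)$. So Proposition \ref{prop-lefschetz} implies $\alpha_0=\partial\alpha_H$, and hence $\alpha=0$.

\emph{Injectivity for $i<n$.} By Proposition \ref{prop-lefschetz}, $M^i(X)_\Q\to M^i(H)_\Q$ is injective. By induction, $\gamma$ is injective on $M^i(H)_\Q$.

\emph{Surjectivity for $i<n$.} Let $v\in D^i(X)^{<1}$. By induction, there is $\alpha_H\in M^i(H)_\Q$ such that $\gamma(\alpha_H)$ is the restriction of $\gamma(v)$ to $H$. Then
$$
\gamma(\partial\alpha_H)=\partial\gamma(\alpha_H)=0,
$$
so $\partial\alpha_H=0$ by Proposition \ref{prop-lefschetz}. Thus $\alpha_H$ is the restriction of some $\alpha\in M^i(X)_\Q$. Since $H^i(X_K,\II)=0$, the restriction $H^i(X_{\bar K},\OO)\to H^i(H_{\bar K},\OO)$ is injective. Hence $\gamma(\alpha)=\gamma(v)$.
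\end{proof}
\end{thm}

\section{Rational points and the Frobenius stable part}

\subsection{}
Now let $k$ be any perfect field. Let $X$ be projective and flat over $R$, with $X_K$ smooth and $X_k$ $F$-pure. Its pullback to $R\otimes_{W(k)}W(\bar k)$ is an $F$-pure degeneration, and we use this pullback to define $D^i(X)$. The group $\Gal(\bar K/K)$ acts semilinearly on $D^i(X)$. Both maps $\gamma$ are equivariant by transport of structure, and so is $\spe$. Thus Theorem \ref{thm-main} gives Theorem \ref{intro-main}.

\begin{corollary}\label{cor-crystalline}
For all $i$ the following holds.
\begin{itemize}
\item[(i)] The inertia group acts trivially on $D^i(X)^{<1}$, and
$$
H^i(X_k,W\OO_{X_k})\otimes\Q\cong D_{\rm crys}(H^i_{\et}(X_{\bar K},\Q_p))^{<1}.
$$
\item[(ii)] If $\lambda_1,\dots,\lambda_m$ are the slopes of $H^i(X_k,W\OO_{X_k})\otimes\Q$, with multiplicities, then
$$
\sum_{\nu=1}^m(1-\lambda_\nu)\leq\dim_KH^i(X_K,\OO).
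$$
\end{itemize}
\begin{proof}
For (i): Witt vector cohomology tensored with $\Q$ commutes with the extension $\bar k/k$, being the slope $<1$ part of rigid cohomology \cite{BBE}. Take Galois invariants in Theorem \ref{intro-main}, and recall that $N=0$ on $D^i(X)^{<1}$.

For (ii): The submodule $D'=D^i(X)^{<1}$ satisfies
$$
m-\dim_KH^i(X_K,\OO)\leq t_H(D')\leq t_N(D')=\sum_\nu\lambda_\nu.
$$
\end{proof}
\end{corollary}

\begin{corollary}\label{cor-invariant}
For all $i$ and every open subgroup $I$ of the inertia group, the specialization map
$$
H^i_{\et}(X_{\bar k},\Q_p)\xr{}H^i_{\et}(X_{\bar K},\Q_p)^I
$$
is an isomorphism.
\begin{proof}
We may suppose that $k=\bar k$. By \cite[\textsection 2]{Cha}, the maps $\Z/p^r\to W_r\OO$ identify $H^i_{\et}(X_k,\Q_p)\otimes K_0$ with the slope zero part of $M^i(X)_\Q$.

Let $\xi\in H^i_{\et}(X_k,\Q_p)=H^i_{\et}(X,\Q_p)$. Let $\bar\xi\in H^i(X_K,\OO)$ be its image under the maps $\Z/p^r\to\OO_X/p^r$. Then $\gamma(\xi)$ is the constant sequence $\bar\xi$.

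Suppose that $\xi$ vanishes on $X_{\bar K}$. Then $\bar\xi$ vanishes in the pro-\'etale cohomology $H^i(X_C,\widehat{\OO})$, where $C$ is the completion of $\bar K$. The map $H^i(X_C,\OO)\to H^i(X_C,\widehat{\OO})$ is injective, because the Hodge--Tate spectral sequence degenerates \cite{Scho}. So $\gamma(\xi)=0$, and $\xi=0$ by Theorem \ref{thm-main}. This proves injectivity.

The space $H^i_{\et}(X_{\bar K},\Q_p)^I\otimes K_0$ embeds into the slope zero part of $D^i(X)$. By Theorem \ref{thm-main}, this part has the same dimension as $H^i_{\et}(X_k,\Q_p)$. This proves surjectivity.
\end{proof}
\end{corollary}

\subsection{}
Finally, suppose that $k$ is finite, with $q=p^a$ elements.

\begin{corollary}\label{cor-congruence}
Let $X$ be projective and flat over $R$, with smooth generic fibre and $F$-pure special fibre.
\begin{itemize}
\item[(i)] For every lift $\tau\in\Gal(\bar K/K)$ of the geometric Frobenius and every $\ell\neq p$,
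$$
\#X(k)\equiv\sum_{i\geq 0}(-1)^i\Tr(\tau\mid H^i_{\et}(X_{\bar K},\Q_\ell)) \mod q.
$$
In particular, $\#X(k)$ modulo $q$ depends only on $X_K$.
\item[(ii)] If $X_K$ is geometrically connected and $H^i(X_K,\OO)=0$ for all $i>0$, then $\#X(k')\equiv 1 \bmod \#k'$ for every finite extension $k'$ of $k$.
\end{itemize}
\begin{proof}
For (i): The operator $\tau\varphi^a$ on $D^i(X)$ is linear. By a theorem of Ochiai \cite{Och}, the right hand side of the congruence is an integer and is equal to
$$
\sum_{i\geq 0}(-1)^i\Tr(\tau\varphi^a\mid D^i(X)).
$$
On the part of slope $\lambda$, the eigenvalues of $\tau\varphi^a$ have the $p$-adic valuation of $q^\lambda$. So the parts of slope $\geq 1$ contribute a multiple of $q$. By Theorem \ref{intro-main}, the trace on $D^i(X)^{<1}$ is the trace of $F^a$ on $H^i(X_k,W\OO_{X_k})\otimes\Q$. The assertion now follows from the trace formula \cite[Corollary~1.3]{BBE}.

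For (ii): By Corollary \ref{cor-crystalline}, the Witt vector cohomology of $X_k$ tensored with $\Q$ is that of $\Spec k$. Apply the trace formula over $k'$.
\end{proof}
\end{corollary}

\begin{example}\label{example}
Let $p\equiv 1 \bmod 3$ and $R=\Z_p$. The plane cubic
$$
X:\quad y^2z=x^3+pz^3
$$
is a regular scheme. Its special fibre is a cuspidal cubic, which is not $F$-pure. That fibre is universally homeomorphic to $\mathbb{P}^1$, so
$$
H^1(X_k,W\OO_{X_k})\otimes\Q=0,\qquad\#X(k)=p+1.
$$
The generic fibre has potentially good ordinary reduction. Thus $D^1(X)^{<1}$ has dimension one, and the trace of $\tau$ on $H^1_{\et}(X_{\bar K},\Q_\ell)$ is prime to $p$. So Theorem \ref{thm-main} and Corollary \ref{cor-congruence}(i) both fail if $F$-purity of $X_k$ is replaced by regularity of $X$.

A nodal cubic, on the other hand, is $F$-pure. If it is the special fibre of a plane cubic $X$ with smooth generic fibre, then $D^1(X)$ has slopes $0$ and $1$. The rigid cohomology $H^1_{\rm rig}(X_k)$ has dimension one and slope zero. So the comparison does not extend to slope $1$.
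\end{example}

\end{document}
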